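\documentclass[12pt]{article}

\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}

\title{Limit laws for empirical optimal transport maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $d\geq2$, and let $T=Du$ and $T_n$ be the Brenier maps from $f\,dx$ to $g\,dy$ and to the empirical measure of $n$ independent samples from $g\,dy$. Here $f$ is defined on a bounded convex domain in $\R^d$, and the data are smooth and nondegenerate. At every interior point we prove the convergence in law
\[
\varepsilon_n^{-1}\bigl(T_n(x)-T(x)\bigr)\ \Longrightarrow\ \bigl(f(x)g(T(x))\bigr)^{-\frac1{2d}}\,D^2u(x)^{\frac12}\,\xi_d,
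\]
where $\varepsilon_n=\sqrt{\log n/n}$ for $d=2$ and $\varepsilon_n=n^{-1/d}$ for $d\geq3$. The law of $\xi_d$ depends only on $d$. It is Gaussian in the plane. In higher dimensions it is not Gaussian, and it comes from a Monge--Amp\`ere cell problem with Poisson data. The divergence-free structure of the linearized equation gives uniqueness for this cell problem and rules out a macroscopic correction of the same order. We also obtain the optimal uniform rate for $d\geq3$, and a central limit theorem for smooth functionals of $T_n$ in every dimension.
\end{abstract}

\section{Introduction}

The subject of this paper is the asymptotic distribution of the optimal transport map onto a random sample. Let $d\geq2$, and let $\Omega\subset\R^d$ be a bounded convex domain with smooth boundary. We fix
\begin{equation}
\label{eq:data}
f,u\in C^\infty(\overline\Omega),\qquad f>0\ \text{ and }\ D^2u>0\ \text{ on }\overline\Omega,\qquad\int_\Omega f\,dx=1.
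\end{equation}
Put $\mu:=f\,dx$, $T:=Du$ and $\Omega^*:=T(\Omega)$, and let $g$ be the density of $\nu:=T_\#\mu$. Then $T$ is the optimal map from $\mu$ to $\nu$ for the quadratic cost, and
\begin{equation}
\label{eq:effective}
g(Du)\det D^2u=f\quad\text{in }\Omega,\qquad Du(\Omega)=\Omega^*.
\end{equation}

Let $Y_1,\ldots,Y_n$ be independent with law $\nu$, where $n\geq2$. By Brenier's theorem \cite{Br}, there is a convex function $u_n$, unique on $\Omega$ up to a constant, with
\begin{equation}
\label{eq:empirical}
u_n(x)=\max_{1\leq i\leq n}(x\cdot Y_i-v_i),\qquad(Du_n)_\#\mu=\frac1n\sum_{i=1}^n\delta_{Y_i}.
\end{equation}
For $x\in\overline\Omega$, we set $T_n(x):=Y_i$, where $i$ is the first index attaining the maximum. This is the \emph{empirical optimal transport map}. On the line, $T_n(x)$ is a sample quantile, and it is classical that $\sqrt n\,(T_n(x)-T(x))$ is asymptotically normal. We determine what replaces this theorem when $d\geq2$.

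The map $T_n$ serves as a multivariate quantile function in the work of Chernozhukov, Galichon, Hallin, and Henry \cite{CGHH}, who proved consistency. Ghosal and Sen \cite{GS} gave rates in $L^2$ and slower locally uniform rates. Manole, Balakrishnan, Niles-Weed, and Wasserman \cite{MBNW1} bounded the $L^2$ error by the Wasserstein distance from the sample to $\nu$. Limit laws for transport maps are available when the target has a fixed finite support \cite{SGK}, when the problem is regularized by entropy \cite{GKRS}, and, on the torus, when the sample is first smoothed by a kernel \cite{MBNW2}. To our knowledge, the limit law of $T_n$ itself has remained open for continuous targets; see \cite{BMW,dBGLR} for surveys of this circle of questions.

The closest results concern the matching problem, in which $\mu=\nu$ is uniform and $T$ is the identity. Caracciolo, Lucibello, Parisi, and Sicuro \cite{CLPS} proposed to linearize the Monge--Amp\`ere equation. In the plane, this was justified for the cost by Ambrosio, Stra, and Trevisan \cite{AST}, and for the map in $L^2$ by Ambrosio, Glaudo, and Trevisan \cite{AGT}. Goldman, Huesmann, and Otto \cite{GHO} developed a large-scale regularity theory that reaches the microscopic scale. With it, Goldman and Huesmann \cite{GH} proved Gaussian fluctuations of the displacement at mesoscopic scales on tori of dimension two and three. For the uniform measure, these estimates contain the main ingredient of the planar limit law. For $d\geq3$, however, the error made by linearizing at a point is as large as $T_n(x)-T(x)$ itself. Huesmann and Sturm \cite{HS} constructed an equivariant transport from Lebesgue measure to the Poisson process, unique among those of minimal mean cost. Recently, Feng and Mordant \cite{FM} and Feng \cite{Fe} studied the fluctuations of the cost on the torus, and Xu \cite{Xu} studied the mean cost between distinct planar distributions.

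\medskip

The limit is described by a cell problem. Fix a nonnegative radial function $\eta\in C_c^\infty(B_1)$ with integral one, and write $\eta_R:=R^{-d}\eta(\cdot/R)$ and $\gamma:=1/(d+2)$. A convex function $U:\R^d\to\R$ is a \emph{cell potential} for a locally finite set $P\subset\R^d$ if, for some constant $C$,
\begin{equation}
\label{eq:cell}
(DU)_\#\,dz=\sum_{Y\in P}\delta_Y,\qquad|DU(z)-z|\leq C(1+|z|)^\gamma\quad\text{a.e.}
\end{equation}
It is \emph{centered} if $U(0)=0$ and $\int\eta_{2^k}(z)(DU(z)-z)\,dz\to0$ as $k\to\infty$. We use the notation
\[
\begin{array}{llll}
\varepsilon_n:=\sqrt{\log n/n},\quad&\delta_n:=\log n/\sqrt n,\quad&J(t):=t^2/\log(2+1/t)\quad&\text{if }d=2,\\[1mm]
\varepsilon_n:=n^{-1/d},&\delta_n:=(\log n/n)^{1/d},\quad&J(t):=t^d&\text{if }d\geq3.
\end{array}
\]

\begin{Theorem}
\label{thm:pointwise}
For each $d\geq2$ there is a random vector $\xi_d$, whose law depends only on $d$, with the following property. If \eqref{eq:data} holds and $x\in\Omega$, then
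\begin{equation}
\label{eq:limit}
\varepsilon_n^{-1}\bigl(T_n(x)-T(x)\bigr)\ \Longrightarrow\ \bigl(f(x)g(T(x))\bigr)^{-\frac1{2d}}\,D^2u(x)^{\frac12}\,\xi_d.
\end{equation}
At finitely many distinct points the convergence is joint, and the limits are independent.

The vector $\xi_2$ has law $N(0,\frac1{8\pi}I)$. For $d\geq3$, the Poisson process of unit intensity has almost surely exactly one centered cell potential $U$, and $\xi_d=DU(0)$. In this case the law of $\xi_d$ is orthogonally invariant, and
\[
e^{-|B_1|t^d}\leq\PP(|\xi_d|>t)\leq Ce^{-ct^d}\qquad\forall\,t>0.
\]
In particular, it is not Gaussian.
\end{Theorem}

The proof yields deviation bounds that hold up to the boundary.

\begin{Theorem}
\label{thm:uniform}
Assume \eqref{eq:data}. There are $c,C>0$, depending only on $\Omega$, $f$ and $u$, such that for all $x\in\overline\Omega$ and $t>0$,
\[
\PP\bigl(|T_n(x)-T(x)|>t\bigr)\leq Ce^{-cnJ(t)},\qquad\PP\Bigl(\sup_{\overline\Omega}|T_n-T|>t\Bigr)\leq Ct^{-d}e^{-cnJ(t)}.
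\]
Consequently, $\E\sup_{\overline\Omega}|T_n-T|^p\leq C_p\delta_n^p$ for every $1\leq p<\infty$.
\end{Theorem}

Smooth averages of $T_n$ fluctuate on the smaller scale $n^{-1/2}$. Given $\varphi\in C^\infty(\R^d\times\R^d)$, let $\psi\in C^\infty(\overline{\Omega^*})$ be the solution of the Neumann problem
\begin{equation}
\label{eq:influence}
\int_\Omega\bigl(D\psi(T(x))-D_y\varphi(x,T(x))\bigr)\cdot D\phi(x)\,d\mu=0\quad\forall\,\phi\in H^1(\Omega),\qquad\int\psi\,d\nu=0.
\end{equation}
Set $\Phi(x,y):=\varphi(x,y)-\psi(y)$ and
\[
\beta_\varphi:=\frac{\E|\xi_d|^2}{2d}\int_\Omega\bigl(f(x)g(T(x))\bigr)^{-\frac1d}\operatorname{tr}\bigl(D^2u(x)\,D_y^2\Phi(x,T(x))\bigr)\,d\mu.
\]

\begin{Theorem}
\label{thm:functional}
Assume \eqref{eq:data}, and define $\mathcal R_n$ by
\[
\int_\Omega\varphi(x,T_n(x))\,d\mu=\int_\Omega\varphi(x,T(x))\,d\mu+\frac1n\sum_{i=1}^n\psi(Y_i)+\mathcal R_n.
\]
Then $\varepsilon_n^{-2}\E\mathcal R_n\to\beta_\varphi$ and $\operatorname{Var}\mathcal R_n\leq C_\varphi n^{-1-1/d}(\log n)^5$. Hence, in every dimension,
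\[
\sqrt n\left(\int_\Omega\varphi(x,T_n(x))\,d\mu-\E\int_\Omega\varphi(x,T_n(x))\,d\mu\right)\ \Longrightarrow\ N\Bigl(0,\int\psi^2\,d\nu\Bigr).
\]
\end{Theorem}

\begin{Remark}
For $d\geq3$, the uniform rate $\delta_n$ is optimal. With probability tending to one, $\Omega^*$ contains a ball of radius $c\delta_n$ free of sample points, and then $\sup|T_n-T|\geq c\delta_n$.
\end{Remark}

\begin{Remark}
For $d\leq3$ one has $\varepsilon_n^2=o(n^{-1/2})$. The central limit theorem can then be centered at $\int\varphi(x,T)\,d\mu$, and it already follows from linearization and known $L^2$ bounds. The variance estimate is needed for $d\geq4$, where the bias is in general not negligible. For example, $\varphi=|x-y|^2$ gives $D_y^2\Phi(x,T)=2(D^2u)^{-1}$, and so $\beta_\varphi>0$.
\end{Remark}

\begin{Remark}
By the results of Caffarelli \cite{Ca} and Urbas \cite{Ur}, condition \eqref{eq:data} holds whenever $\Omega$ and $\Omega^*$ are smooth and uniformly convex and $f,g$ are smooth and positive on their closures. Our proofs use that the source $\mu$ has a density. They do not cover the problem in which both measures are sampled.
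\end{Remark}

We regard \eqref{eq:effective} as the homogenized form of \eqref{eq:empirical}. The guiding idea is taken from the periodic theory of Jin, Li, Tran, and Tu \cite{JLTT1,JLTT2}. They attach a cell corrector to the background Hessian and density at each point, and they use the divergence-free Newton tensor to show that the first macroscopic correction vanishes. A sample has no period and no density, so the existence and uniqueness of the corrector become the main issue. We obtain existence from a weighted blow-up argument. Uniqueness is a nonperiodic counterpart of the Liouville theorem of Caffarelli and Li \cite{CL}. Its proof rests on the discrete form of the divergence-free identity.

Section~\ref{sec:prelim} collects the facts about cells and the linearized equation, and proves the displacement estimate. Section~\ref{sec:corrector} treats the cell problem and proves the three theorems.

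\section{Preliminaries}
\label{sec:prelim}

Unless stated otherwise, the constants $c,C>0$ depend only on $\Omega$, $f$, $u$ and $\eta$. We write
\[
b:=T_n-T,\qquad X_i:=T^{-1}(Y_i),\qquad\mu_n:=\frac1n\sum_{i=1}^n\delta_{X_i}.
\]
Thus $b=D(u_n-u)$ almost everywhere, and the $X_i$ are independent with law $\mu$. The area of a face $F$ is denoted by $|F|$. The radial symmetry of $\eta$ plays no role in this section.

\subsection{Laguerre cells}

Consider finitely many affine functions $l_i(x)=x\cdot Y_i-v_i$ with distinct slopes on a convex body. Let $V_i$ be the set where $l_i=\max_jl_j$, and put $F_{ij}:=V_i\cap V_j$ and $\ell_{ij}:=|Y_i-Y_j|$. The measure $\Delta\max_jl_j$ is carried by the faces and has density $\ell_{ij}$ on $F_{ij}$.

Suppose that every $V_i$ has positive volume. For continuous $q$, the integral $\int_{V_i}q$ is then a $C^1$ function of the parameters $(Y_j,v_j)_j$, and its variation is
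\begin{equation}
\label{eq:variation}
\frac d{dt}\int_{V_i}q\,dx=\sum_{j\neq i}\int_{F_{ij}}q\,\frac{\dot l_i-\dot l_j}{\ell_{ij}}\,d\mathcal H^{d-1};
\end{equation}
see \cite{dGKL}. Indeed, $(\dot l_i-\dot l_j)/\ell_{ij}$ is the outward velocity of $F_{ij}$. For fixed $i$, the hyperplanes $\{l_i=l_j\}$ are distinct and none of them supports the body, since otherwise some cell would be null.

If $V_i$ does not meet the boundary of the body, the divergence theorem gives
\begin{equation}
\label{eq:divfree}
\sum_{j\neq i}\frac{|F_{ij}|}{\ell_{ij}}\,(Y_j-Y_i)=0.
\end{equation}
By \eqref{eq:variation}, the numbers $|F_{ij}|/\ell_{ij}$ are the coefficients of the linearized discrete Monge--Amp\`ere operator. Thus \eqref{eq:divfree} is the discrete version of $\operatorname{div}\operatorname{cof}D^2v=0$.

We also need the case of constant density.

\begin{Lemma}
\label{lem:flat}
Let $H$ be $\R^d$ or an open half-space, and let $U$ be convex on $H$. Suppose that $DU$ pushes Lebesgue measure on $H$ to itself and that $|DU(z)-z|\leq C(1+|z|)^\gamma$. Then $DU(z)=z+\xi$ for a vector $\xi$ with $H+\xi=H$.
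\end{Lemma}

\begin{proof}
Let $H=\R^d$. The slopes that are subgradients of $U$ at two different points form a null set, whose preimage under $DU$ is therefore null. Hence $|\partial U(E)|=|(DU)^{-1}(\partial U(E))|=|E|$ for every Borel set $E$. So $U$ is an entire Alexandrov solution of $\det D^2U=1$. The J\"orgens--Calabi--Pogorelov theorem states that such a solution is a quadratic polynomial; see \cite[Chapter~4]{Fi}. The growth bound forces $D^2U=I$.

For a half-space, we may conjugate $DU$ by an isometry and assume that $H=\{z_d>0\}$. Then $\partial_dU\geq0$, so the even extension of $U$ is convex, and the first case applies to it. Evenness gives $\xi\cdot e_d=0$.
\end{proof}

\subsection{The linearized equation}

Set $a:=f(D^2u)^{-1}=g(T)\operatorname{cof}D^2u$. The map $S:=T^{-1}\circ T_n$ pushes $\mu$ to $\mu_n$. Since $b(z)=T(S(z))-T(z)$ and $u$ is uniformly convex,
\[
|S(z)-z|\leq C|b(z)|,\qquad f(z)(S(z)-z)=a(z)b(z)+O(|b(z)|^2).
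\]
For $\zeta\in C^2(\overline\Omega)$, a Taylor expansion of $\zeta(S(z))$ therefore gives
\begin{equation}
\label{eq:linearization}
\left|\int\zeta\,d(\mu_n-\mu)-\int_\Omega aD\zeta\cdot b\,dz\right|\leq C\int_\Omega|b(z)|^2\sup_{[z,S(z)]}\bigl(|D\zeta|+|D^2\zeta|\bigr)\,dz.
\end{equation}

We apply this to smoothed dipoles. For $B_R(x)\subset\Omega$, let $\zeta_{x,R}=(\zeta^1,\ldots,\zeta^d)$ solve
\begin{equation}
\label{eq:dipole}
\int_\Omega aD\zeta^k\cdot D\phi\,dz=\int_\Omega\eta_R(z-x)\,\partial_k\phi\,dz\quad\forall\,\phi\in H^1(\Omega),\qquad\int\zeta^k\,d\mu=0,
\end{equation}
and define
\[
L(x,R):=\frac1n\sum_{i=1}^n\zeta_{x,R}(X_i).
\]

\begin{Lemma}
\label{lem:dipole}
For $j=0,1,2$ and $z\in\overline\Omega$,
\begin{equation}
\label{eq:dipole-bound}
|D^j\zeta_{x,R}(z)|\leq C(R+|z-x|)^{1-d-j}.
\end{equation}
In particular, $\int|\zeta_{x,R}|^2\,d\mu\leq CR^2/J(R)$. If $d=2$ and $x\in\Omega$ is fixed, then
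\begin{equation}
\label{eq:covariance}
\lim_{R\to0}\frac1{\log(1/R)}\int\zeta_{x,R}\otimes\zeta_{x,R}\,d\mu=\Sigma(x):=\frac{D^2u(x)}{4\pi\sqrt{f(x)g(T(x))}}.
\end{equation}
\end{Lemma}

\begin{proof}
Suppose that $\int aDv\cdot D\phi=\int q\cdot D\phi$ for all $\phi\in H^1(\Omega)$. Then $\|Dv\|_{L^2}\leq C\|q\|_{L^2}$. For $z\in\overline\Omega$, $\varrho\leq\operatorname{diam}\Omega$ and $B=\Omega\cap B_\varrho(z)$, the local Schauder estimates for the conormal problem give
\begin{equation}
\label{eq:schauder}
|Dv(z)|+\varrho|D^2v(z)|\leq C\varrho^{-d/2}\|Dv\|_{L^2(B)}+C\sum_{j=0}^2\varrho^j\|D^jq\|_{L^\infty(B)}.
\end{equation}
If $q$ vanishes on $B_\varrho(x)$ and $\varrho\geq2R$, it follows that
\[
\left|\int q\cdot D\zeta^k\right|=\left|\int\eta_R(z-x)\,\partial_kv\right|\leq C\varrho^{-d/2}\|q\|_{L^2}.
\]
By duality, $\|D\zeta^k\|_{L^2(\Omega\setminus B_\varrho(x))}\leq C\varrho^{-d/2}$. We also have $\|D\zeta^k\|_{L^2(\Omega)}\leq CR^{-d/2}$. Apply \eqref{eq:schauder} to $\zeta^k$, with radius $R$ if $|z-x|\leq4R$ and with radius $|z-x|/2$ otherwise. This proves \eqref{eq:dipole-bound} for $j=1,2$. The case $j=0$ follows by summing the oscillations over dyadic annuli centered at $x$ and using the normalization.

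Now let $d=2$ and $a_0:=a(x)$. The functions $\varrho\,\zeta_{x,R}(x+\varrho z)$ are bounded by $C/|z|$. As $\varrho\to0$ and $R/\varrho\to0$, they converge locally uniformly off the origin to the unique decaying solution of $\operatorname{div}(a_0D\zeta^k)=\partial_k\delta_0$, namely
\[
\zeta(z)=\frac{a_0^{-1}z}{2\pi\sqrt{\det a_0}\,(z\cdot a_0^{-1}z)}.
\]
In this range, the annulus $\{\varrho<|a_0^{-1/2}(z-x)|<2\varrho\}$ contributes
\[
\frac{f(x)a_0^{-1}}{4\pi\sqrt{\det a_0}}\log2+o(1)=\Sigma(x)\log2+o(1)
\]
to the integral in \eqref{eq:covariance}. The ball $B_R(x)$ and each of the other dyadic annuli contribute $O(1)$. Summation gives \eqref{eq:covariance}.
\end{proof}

\subsection{A displacement estimate}

For $x\in\overline\Omega$ and $r>0$, introduce the weight
\[
\omega_{x,r}(z):=r^{1-\gamma}(r+|z-x|)^\gamma.
\]
Since $\Omega$ is convex, there is $C_0$ with the following property. For $x\in\overline\Omega$ and $R\leq1/C_0$, some $x'\in R\mathbb Z^d$ satisfies
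\begin{equation}
\label{eq:nearby}
|x'-x|\leq C_0R,\qquad B_R(x')\subset\Omega.
\end{equation}

Suppose that $|b|\leq\omega_{x,r}$ on $\overline\Omega$, that $x'$ is any point satisfying \eqref{eq:nearby}, and that $R/r$ exceeds a large constant. Then
\[
|b(z)|\leq Cr^{1-\gamma}(R+|z-x'|)^\gamma\leq C(r/R)^{1-\gamma}(R+|z-x'|).
\]
Thus $R+|\cdot-x'|$ varies by a bounded factor on each segment $[z,S(z)]$. Take $\phi=u_n-u$ in \eqref{eq:dipole}. By \eqref{eq:linearization}, \eqref{eq:dipole-bound} and $\gamma\leq1/4$,
\begin{equation}
\label{eq:averaged}
\left|L(x',R)-\int\eta_R(z-x')b(z)\,dz\right|\leq Cr^{2-2\gamma}\int_{\R^d}(R+|z|)^{2\gamma-d-1}\,dz\leq Cr\Bigl(\frac rR\Bigr)^{1/2}.
\end{equation}

The next lemma, which is deterministic, passes from this average to a point value. We call $\mu_n$ \emph{$m$-uniform at $(x,r)$} if $|\mu_n(Q)-\mu(Q)|\leq|Q|/m$ for every half-open cube $Q$ of the grid $(r/m)\mathbb Z^d$ that meets $B_{mr}(x)$.

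\begin{Lemma}
\label{lem:point}
For every $\theta>0$ there are $K,m\geq1$ and $0<r_0\leq1/(C_0K)$ with the following property. Let $x\in\overline\Omega$ and $r\leq r_0$. If $|b|\leq\omega_{x,r}$ on $\overline\Omega$ and $\mu_n$ is $m$-uniform at $(x,r)$, then
\[
|b(x)-L(x',Kr)|\leq\theta r
\]
for every $x'$ satisfying \eqref{eq:nearby} with $R=Kr$.
\end{Lemma}

\begin{proof}
Fix $K$ so large that \eqref{eq:averaged} applies with $R=Kr$ and its right-hand side is at most $\theta r/2$. If the lemma fails, there are configurations that satisfy the hypotheses at $(x_j,r_j)$, with $r_j\to0$ and $m_j\to\infty$, and points $x_j'$ such that
\begin{equation}
\label{eq:contradiction}
\left|b_j(x_j)-\int\eta_{Kr_j}(z-x_j')b_j(z)\,dz\right|>\frac{\theta r_j}2.
\end{equation}
Denote their potentials by $u^j$. We pass to subsequences freely. Let $x_j\to x_\infty$ and $A:=D^2u(x_\infty)$. The convex sets $\Omega_j:=r_j^{-1}A^{1/2}(\Omega-x_j)$ converge to a set $H$, which is $\R^d$ or a half-space, with $0\in\overline H$. On $\overline{\Omega_j}$, set
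\[
\begin{aligned}
U_j(z)&:=r_j^{-2}\bigl(u^j(x_j+r_jA^{-1/2}z)-u^j(x_j)-r_jT(x_j)\cdot A^{-1/2}z\bigr),\\
\Theta_j(z)&:=r_j^{-1}A^{-1/2}\bigl(T(x_j+r_jA^{-1/2}z)-T(x_j)\bigr).
\end{aligned}
\]
The maps $\Theta_j$ are uniformly bi-Lipschitz and converge locally uniformly to the identity. Moreover,
\[
DU_j(z)-\Theta_j(z)=r_j^{-1}A^{-1/2}b_j(x_j+r_jA^{-1/2}z),\qquad|DU_j(z)-\Theta_j(z)|\leq C(1+|z|)^\gamma.
\]
Hence $U_j$ converges locally uniformly in $H$ to a convex function $U$, and $DU_j\to DU$ almost everywhere. The local Lipschitz bounds show that $U$ extends continuously to $\overline H$, with $U(0)=0$.

The image of the rescaled measure $\mu$ under $DU_j$ equals the image of the rescaled empirical measure under $\Theta_j$. By $m_j$-uniformity, both rescaled measures converge vaguely to the same multiple of Lebesgue measure on $H$. Since $|DU_j(z)|\geq c|z|-C$, the preimages of a compact set stay bounded. Therefore $DU$ pushes Lebesgue measure on $H$ to itself. Lemma~\ref{lem:flat} gives $U(z)=\frac12|z|^2+\xi\cdot z$, with $H+\xi=H$. By dominated convergence, the integral in \eqref{eq:contradiction}, divided by $r_j$, tends to $A^{1/2}\xi$.

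The bounded vectors $r_j^{-1}A^{-1/2}b_j(x_j)$ are subgradients of $U_j$ at the origin, and they belong to $\Theta_j(\overline{\Omega_j})$. Their limit $\xi'$ thus lies in $\overline H$ and satisfies $U(z)\geq\xi'\cdot z$ on $\overline H$. The choice $z=\xi'-\xi\in\overline H$ gives $\frac12|\xi'-\xi|^2\geq|\xi'-\xi|^2$. So $\xi'=\xi$, which contradicts \eqref{eq:contradiction}.
\end{proof}

\begin{Proposition}
\label{prop:tail}
For all $x_0\in\overline\Omega$ and $t>0$,
\[
\PP\bigl(|b|\leq\omega_{x_0,t}\text{ on }\overline\Omega\bigr)\geq1-Ce^{-cnJ(t)}.
\]
\end{Proposition}

\begin{proof}
We may assume that $t\leq\operatorname{diam}\Omega^*$ and $nJ(t)\geq1$. Suppose that the inequality $|b|\leq\omega_{x_0,t}$ fails, and let $s>t$ be the least number with $|b|\leq\omega_{x_0,s}$. Since $\omega_{x_0,s/2}\geq\frac12\omega_{x_0,s}$, there is $x\in\overline\Omega$ with $|b(x)|\geq\frac12\omega_{x_0,s}(x)$. Let $r$ be the integer power of two with $\omega_{x_0,s}(x)\leq r<2\omega_{x_0,s}(x)$. As $\omega_{x_0,s}(x)\leq s+|x-x_0|$, we have
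\[
\omega_{x_0,s}(z)\leq\omega_{x_0,s}(x)\Bigl(1+\frac{|z-x|}{s+|x-x_0|}\Bigr)^\gamma\leq\omega_{x,r}(z).
\]
Using also $\omega_{x_0,t}(x)\leq r$, we obtain
\[
|b|\leq\omega_{x,r},\qquad|b(x)|>r/4,\qquad r\geq t,\qquad|x-x_0|\leq t(r/t)^{1/\gamma}.
\]
By Lemma~\ref{lem:point} with $\theta=1/8$, one of the following holds:
\begin{itemize}
\item[(i)] $\sup|b|>r_0/4$;
\item[(ii)] $r\leq r_0$, and $\mu_n$ is not $m$-uniform at $(x,r)$;
\item[(iii)] $r\leq r_0$, and $|L(x',Kr)|>r/8$ for some $x'\in Kr\mathbb Z^d$ satisfying \eqref{eq:nearby} with $R=Kr$.
\end{itemize}

For a given $r$, the cubes in (ii) and the points in (iii) belong to deterministic families of size at most $C(r/t)^{d/\gamma}$. By Bernstein's inequality, each cube violates the uniformity condition with probability at most $2e^{-cnr^d}$. The vectors $\zeta_{x',Kr}(X_i)$ have mean zero, are bounded by $Cr^{1-d}$, and have variance at most $Cr^2/J(r)$. The same inequality therefore gives $\PP(|L(x',Kr)|>r/8)\leq Ce^{-cnJ(r)}$. Since $J(r)\geq(r/t)^2J(t)$, the total probability of (ii) and (iii) is at most
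\[
C\sum_{r\in2^{\mathbb Z},\ r\geq t}(r/t)^{d/\gamma}e^{-cnJ(r)}\leq Ce^{-cnJ(t)}.
\]

For (i), consider any deterministic sequence of configurations whose empirical measures converge weakly to $\mu$. By the Arzel\`a--Ascoli theorem and uniqueness of the Brenier map, their normalized potentials converge uniformly to $u$. Suppose that $x_j\to x$ and that the images of $x_j$ converge to $T(x'')$, where $x''\in\overline\Omega$. Then $x$ and $x''$ both minimize the strictly convex function $u(z)-T(x'')\cdot z$ on $\overline\Omega$, so $x=x''$. Hence $\sup|b|\to0$ along the sequence. It follows that (i) forces $|\mu_n(Q)-\mu(Q)|\geq c$ for one of finitely many fixed cubes $Q$. This has probability at most $Ce^{-cn}$, which suffices because $J(t)\leq C$.
\end{proof}

\section{Corrector expansions for empirical measures}
\label{sec:corrector}

We first explain the argument by a formal computation modeled on \cite{JLTT2}; it is not used in the proofs. Let $\varepsilon=n^{-1/d}$, and suppose that
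\[
u_n(x)=u(x)+\varepsilon u^{(1)}(x)+\varepsilon^2u^{(2)}(x,x/\varepsilon)+\cdots,
\]
where the gradient of $u^{(2)}$ in the fast variable has mean zero. Both corrections enter $T_n-T$ at order $\varepsilon$. After a linear change of variables determined by $D^2u(x)$ and $f(x)$, the equation for $u^{(2)}$ becomes \eqref{eq:cell}. On the other hand, \eqref{eq:linearization} gives
\[
\varepsilon\int_\Omega aD\zeta\cdot Du^{(1)}\,dx=O(\varepsilon^2+\varepsilon^{d/2})
\]
for smooth $\zeta$. For $d\geq3$ this forces $Du^{(1)}=0$, and the cell problem alone determines the limit. For $d=2$, the sampling noise survives in $u^{(1)}$ and dominates by a logarithmic factor.

To identify the limit for $d\geq3$, we need uniqueness for \eqref{eq:cell}. We prove it by an excess decay in the manner of Avellaneda and Lin \cite{AL}. Because of \eqref{eq:divfree}, affine functions solve the linearized equation exactly, so no first-order correctors have to be constructed. Comparing the operator with the Laplacian face by face is a standard device for finite volume schemes \cite{EGH}. It was applied to random walks by Bou-Rabee and Gwynne \cite{BG}.

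\begin{Theorem}
\label{thm:liouville}
Let $U_0$ and $U_1$ be cell potentials for the same locally finite set $P$. Then $U_1(z)-U_0(z-\xi)$ is constant for some $\xi\in\R^d$. In particular, $P$ has at most one centered cell potential.
\end{Theorem}

\begin{proof}
In this proof, constants depend on $d$ and on the constants in \eqref{eq:cell}.

\smallskip

\noindent\textbf{Step 1. A linear equation for the difference.}
Let $v_0,v_1$ be the Legendre transforms of $U_0,U_1$. For $0\leq t\leq1$, put $v_t:=(1-t)v_0+tv_1$, and let $w:=v_1-v_0$. Inverting the subdifferentials in \eqref{eq:cell} gives
\begin{equation}
\label{eq:dual-growth}
|Dv_t(y)-y|+|Dw(y)|\leq C(1+|y|)^\gamma.
\end{equation}
Define $U_t(z):=\max_{Y\in P}(z\cdot Y-v_t(Y))$, and denote the cells by $V_t(Y)$. For $t=0,1$ this recovers the given potentials, because their gradients lie in $P$ almost everywhere. The inequalities defining a cell are linear in $(z,v)$, so
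\[
V_t(Y)\supset(1-t)V_0(Y)+tV_1(Y).
\]
The Brunn--Minkowski inequality yields $|V_t(Y)|\geq1$.

We claim that $V_t(Y)\subset B_{Cs}(Y)$, where $s:=(1+|Y|)^\gamma$. Let $z\in V_t(Y)\setminus\{Y\}$. By \eqref{eq:cell}, every $y\in\R^d$ is within $C(1+|y|)^\gamma$ of $P$. For a large constant $C_1$, there is thus a point $Y'\in P$ within $C_1s$ of $Y+2C_1s\,(z-Y)/|z-Y|$. By \eqref{eq:dual-growth},
\[
C_1s|z-Y|\leq(z-Y)\cdot(Y'-Y)\leq v_t(Y')-v_t(Y)-Y\cdot(Y'-Y)\leq Cs^2,
\]
which proves the claim.

For a pair $e=\{Y,Y'\}$, oriented arbitrarily, set
\[
\ell_e:=|Y'-Y|,\qquad F_t(e):=V_t(Y)\cap V_t(Y'),\qquad c_e:=\frac1{\ell_e}\int_0^1|F_t(e)|\,dt,
\]
and write $\delta_ew:=w(Y')-w(Y)$. We call $e$ an edge if $c_e>0$. By the claim, each site has a finite list of possible neighbors that does not depend on $t$. Hence \eqref{eq:variation} applies. Integrating it in $t$ and using $|V_0(Y)|=|V_1(Y)|$, we find
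\begin{equation}
\label{eq:harmonic}
\sum_{Y'}c_{\{Y,Y'\}}\bigl(w(Y')-w(Y)\bigr)=0\qquad\forall\,Y\in P.
\end{equation}
By \eqref{eq:divfree}, the same equation holds for $w-l$ whenever $l$ is affine.

Let $R$ be large. Choose $r=CR^\gamma\geq1$ so that every cell $V_t(Y)$ meeting $B_{4R}$ lies in $B_r(Y)$. If an edge $e$ meets $B_{2R}$ and has midpoint $z_e$, then $e$ and all the faces $F_t(e)$ lie in $B_r(z_e)$. For $z\in B_R$ and $r\leq\varrho\leq R$, we have
\begin{equation}
\label{eq:mass}
\sum_{e\subset B_\varrho(z)}c_e\ell_e^2\leq\int_0^1\Delta U_t(B_{2\varrho}(z))\,dt\leq C\varrho^d.
\end{equation}
The last inequality follows by testing with a cutoff, since $DU_t$ is within $r$ of the identity on $B_{4R}$. Define the excess by
\[
E(R)^2:=\min_{l\text{ affine}}R^{-d}\sum_{e\subset B_R}c_e|\delta_e(w-l)|^2.
\]
Then \eqref{eq:dual-growth} and \eqref{eq:mass} give $E(R)\leq CR^\gamma$.

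\smallskip

\noindent\textbf{Step 2. Harmonic approximation.}
Fix a large $R$, subtract a minimizing affine function from $w$, and write $E=E(R)$. Set
\[
w_t:=\sum_{Y\in P}w(Y)\mathbf 1_{V_t(Y)},\qquad W:=\int_0^1\eta_r*w_t\,dt,\qquad G(z):=\Bigl(r^{-d}\sum_{e\subset B_{5r}(z)}c_e|\delta_ew|^2\Bigr)^{1/2}.
\]
Then $\|G\|_{L^2(B_{R/2})}\leq CR^{d/2}E$. For $z\in B_{R/2}$, the Cauchy--Schwarz inequality and \eqref{eq:mass} bound the total variation:
\begin{equation}
\label{eq:bv}
\int_0^1|Dw_t|(B_{4r}(z))\,dt\leq\sum_{e\subset B_{5r}(z)}c_e\ell_e|\delta_ew|\leq Cr^dG(z).
\end{equation}
In particular, $|DW|\leq CG$. If $|Y-z|\leq3r$, then $V_t(Y)$ is a subset of $B_{4r}(z)$ of volume at least one. The Poincar\'e inequality for functions of bounded variation gives
\begin{equation}
\label{eq:site}
|w(Y)-W(z)|\leq\int_0^1\bigl\|w_t-(\eta_r*w_t)(z)\bigr\|_{L^1(B_{4r}(z))}\,dt\leq Cr^{d+1}G(z).
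\end{equation}

Let $\chi\in C_c^\infty(B_{R/4})$ and $\phi:=\eta_r*\chi$. Equation \eqref{eq:harmonic} implies $\sum_ec_e\,\delta_ew\,\delta_e\phi=0$. Therefore
\[
\int DW\cdot D\chi\,dz=\int_0^1\sum_e\delta_ew\int_{F_t(e)}\frac{D\phi\cdot(Y'-Y)-\delta_e\phi}{\ell_e}\,d\mathcal H^{d-1}\,dt.
\]
The inner integrand is bounded by
\[
2r\sup_{B_r(z_e)}|D^2\phi|\leq Cr^{1-d}\int_{B_{2r}(z_e)}|D^2\chi|.
\]
Using \eqref{eq:bv} and $\|D^2\chi\|_{L^2}=\|\Delta\chi\|_{L^2}$, we obtain
\[
\left|\int W\Delta\chi\,dz\right|\leq Cr\int G\,|D^2\chi|\,dz\leq CrR^{d/2}E\,\|\Delta\chi\|_{L^2}.
\]
By Weyl's lemma, the orthogonal complement of $\Delta C_c^\infty(B_{R/4})$ in $L^2(B_{R/4})$ consists of harmonic functions. So there is a harmonic function $\Psi$ with
\begin{equation}
\label{eq:approx}
\|W-\Psi\|_{L^2(B_{R/4})}\leq CrR^{d/2}E.
\end{equation}
The Poincar\'e inequality for $W$ shows that $\Psi$ is within $CR^{1+d/2}E$ of a constant in $L^2(B_{R/4})$. Thus $|D\Psi|\leq CE$ and $|D^2\Psi|\leq CE/R$ on $B_{R/8}$.

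\smallskip

\noindent\textbf{Step 3. Decay of the excess.}
Let $0<\tau\leq1/32$, and take $R$ large depending on $\tau$. Let $l$ be the first-order Taylor polynomial of $\Psi$ at the origin, and put $\widehat w:=w-l$. Choose a cutoff $\chi$ equal to one on $B_{\tau R}$, supported in $B_{2\tau R}$, with $|D\chi|\leq C/(\tau R)$. Testing \eqref{eq:harmonic} for $\widehat w$ with $\chi^2\widehat w$ gives
\[
\sum_ec_e|\delta_e(\chi\widehat w)|^2=\sum_ec_e|\delta_e\chi|^2\,\widehat w(Y)\widehat w(Y')\leq\frac C{(\tau R)^2}\sum_{e\subset B_{3\tau R}}c_e\ell_e^2\max_{Y\in e}\widehat w(Y)^2.
\]
For $Y\in e\subset B_{3\tau R}$ and $z\in B_r(z_e)$, estimate \eqref{eq:site} and the bounds on $\Psi$ imply
\[
|\widehat w(Y)|\leq Cr^{d+1}G(z)+|W(z)-\Psi(z)|+C(\tau^2R+r)E.
\]
Square this inequality, average it over $z\in B_r(z_e)$, and sum over $e$. By \eqref{eq:mass} with $\varrho=2r$ and by \eqref{eq:approx},
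\[
E(\tau R)^2\leq C\Bigl(\tau^2+\tau^{-d-2}\,\frac{r^{2d+2}}{R^2}\Bigr)E(R)^2,
\]
with $C$ independent of $\tau$ and $R$. Since $(d+1)\gamma<1$, we have $r^{d+1}/R\to0$. We can therefore fix $\tau$ so that $E(\tau R)\leq\tau^{1/2}E(R)$ for all large $R$. Iteration gives
\[
E(R)\leq\tau^{k/2}E(\tau^{-k}R)\leq C\tau^{k(1/2-\gamma)}R^\gamma\to0\qquad\text{as }k\to\infty.
\]
Hence $E(R)=0$ for all large $R$.

For almost every $t$, any two cells sharing a face of positive area are joined by an edge. The cells that meet $B_{3R/4}$ are connected through such faces, so the sites in $B_{R/2}$ are connected by edges in $B_R$. Thus $w$ is affine on $P\cap B_{R/2}$. This set affinely spans $\R^d$ for large $R$, and so $v_1(Y)-v_0(Y)=\xi\cdot Y+\alpha$ on all of $P$. It follows that $U_1(z)=U_0(z-\xi)-\alpha$.

Finally, the growth bound in \eqref{eq:cell} shows that
\begin{equation}
\label{eq:shift}
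\int\bigl(\eta_R(z+\xi)-\eta_R(z)\bigr)(DU_0(z)-z)\,dz=O(R^{\gamma-1}).
\end{equation}
Consequently $\int\eta_R\,(DU_1-DU_0)\to-\xi$. If both potentials are centered, then $\xi=0$ and $\alpha=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
The first bound follows from Proposition~\ref{prop:tail}, because $\omega_{x,t}(x)=t$. For the second, we may assume that $t\leq\operatorname{diam}\Omega^*$. Cover $\overline\Omega$ by $Ct^{-d}$ balls $B_{t/2}(x_0)$ with $x_0\in\overline\Omega$, and note that $\omega_{x_0,t/2}\leq t$ on each of them. For $M\geq1$,
\begin{equation}
\label{eq:scales}
nJ(M\varepsilon_n)\geq cM^2,\qquad nJ(M\delta_n)\geq cM^2\log n.
\end{equation}
The moment bound follows by integrating the tail.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pointwise}]
We treat the plane first.

\smallskip

\noindent\textbf{Step 1. The case $d=2$.}
Fix $M\geq1$ and $\theta>0$. Let $K$ and $m$ be given by Lemma~\ref{lem:point}, and put $r:=M\varepsilon_n$. Since $nr^2\to\infty$, the measure $\mu_n$ is $m$-uniform at $(x,r)$ with probability tending to one. Lemma~\ref{lem:point}, Proposition~\ref{prop:tail} and \eqref{eq:scales} give
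\begin{equation}
\label{eq:planar}
\limsup_{n\to\infty}\PP\bigl(|b(x)-L(x,Kr)|>\theta M\varepsilon_n\bigr)\leq Ce^{-cM^2}.
\end{equation}
Now
\[
\varepsilon_n^{-1}L(x,Kr)=\sum_{i=1}^n\frac{\zeta_{x,Kr}(X_i)}{\sqrt{n\log n}}.
\]
The summands are independent, have mean zero, and are bounded by $C/\log n$. Since $\log(1/(Kr))\sim\frac12\log n$, the covariance of the sum tends to $\frac12\Sigma(x)$ by \eqref{eq:covariance}. Lindeberg's theorem gives the limit $N(0,\frac12\Sigma(x))$, whatever the values of $M$ and $\theta$. Letting $\theta\to0$ and then $M\to\infty$ in \eqref{eq:planar}, we obtain \eqref{eq:limit}.

For distinct points $x$ and $x'$, the integral $\int|\zeta_{x,Kr}||\zeta_{x',Kr}|\,d\mu$ stays bounded by \eqref{eq:dipole-bound}. The cross-covariances therefore tend to zero, and the joint Gaussian limit has independent components.

\smallskip

\noindent\textbf{Step 2. Compactness for $d\geq3$.}
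Set $A:=D^2u(x)$ and $h:=\bigl(n\sqrt{f(x)g(T(x))}\bigr)^{-1/d}$, and define
\[
\begin{aligned}
U_n(z)&:=h^{-2}\bigl(u_n(x+hA^{-1/2}z)-u_n(x)-hT(x)\cdot A^{-1/2}z\bigr),\\
P_n&:=\{h^{-1}A^{-1/2}(Y_i-T(x)):1\leq i\leq n\}.
\end{aligned}
\]
By \eqref{eq:effective}, $\det A=f(x)/g(T(x))$. Hence the densities of $n\mu$ and $n\nu$ in the rescaled variables both tend to one locally uniformly. In particular, $P_n$ converges in law to the Poisson process $\mathcal P$ of unit intensity.

Choose $\lambda\geq1$ so that $\widetilde\eta(z):=\lambda^d\sqrt{\det A}\,\eta(\lambda A^{1/2}z)$ is supported in $B_1$. Define $\widetilde L$ as $L$, with $\widetilde\eta$ in place of $\eta$. The estimates \eqref{eq:dipole-bound} and \eqref{eq:averaged} hold for this kernel too. Put $R_k:=\lambda2^kh$. Let $M_n$ be the least positive integer $M$ such that
\[
|b|\leq\omega_{x,Mh}\ \text{ on }\overline\Omega,\qquad|\widetilde L(x,R_k)|\leq Mh\,2^{-k/4}\ \text{ for all }k\geq0\text{ with }B_{R_k}(x)\subset\Omega.
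\]
Lemma~\ref{lem:dipole} and $d\geq3$ give $\E|\widetilde L(x,R_k)|^2\leq CR_k^{2-d}/n\leq Ch^22^{-k}$. By Proposition~\ref{prop:tail} and Chebyshev's inequality, $\PP(M_n>M)\leq CM^{-2}$.

Suppose that $M_n=M$. On the rescaled domain,
\[
|DU_n(z)-z|\leq C_M(1+|z|)^\gamma+Ch|z|^2,\qquad|DU_n(z)|\geq c|z|-C_M.
\]
The change of variables turns $\widetilde\eta_{R_k}(\cdot-x)$ into $\eta_{2^k}$. So \eqref{eq:averaged} gives
\[
\left|\int\eta_{2^k}(z)(DU_n(z)-z)\,dz\right|\leq C_M2^{-k/4}+C4^kh
\]
for each $k\geq k_M$ and all large $n$.

The triples $(M_n,P_n,U_n)$ are therefore tight, for vague convergence of $P_n$ and locally uniform convergence of $U_n$. By Skorokhod's theorem, we may assume that any subsequence converging in law converges almost surely. The gradients then converge almost everywhere. The lower bound for $|DU_n|$ lets us pass to the limit in \eqref{eq:empirical}, and the other two bounds pass to the limit as well. Thus the limit of $U_n$ is a centered cell potential for $\mathcal P$.

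\smallskip

\noindent\textbf{Step 3. Identification of the limit.}
By Step 2 and Theorem~\ref{thm:liouville}, $\mathcal P$ has almost surely exactly one centered cell potential $U_{\mathcal P}$. The map $\mathcal P\mapsto U_{\mathcal P}$ is measurable, since its graph is Borel. Hence the whole sequence $(P_n,U_n)$ converges in law to $(\mathcal P,U_{\mathcal P})$, whose law depends only on $d$.

If $U$ is a centered cell potential for $P$, then \eqref{eq:shift} shows that $U(z+y)-U(y)-y\cdot z$ is one for $P-y$. Since $\eta$ is radial, centering is also preserved by orthogonal transformations. By uniqueness, the field $DU_{\mathcal P}(z)-z$ is stationary and isotropic. Fubini's theorem then shows that $U_{\mathcal P}$ is almost surely differentiable at the origin. The vectors $h^{-1}A^{-1/2}b(x)$ are subgradients of $U_n$ at the origin, so they converge in law to $\xi_d:=DU_{\mathcal P}(0)$. This is \eqref{eq:limit}.

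At distinct points, the rescaled samples converge jointly to independent Poisson processes. Each limiting potential is a function of its own process, which gives joint convergence and independence. The upper tail bound for $\xi_d$ follows from Theorem~\ref{thm:uniform}. The lower bound holds because $\xi_d\in\mathcal P$, and $\mathcal P$ misses $\overline{B_t}$ with probability $e^{-|B_1|t^d}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:functional}]
Constants may now depend on $\varphi$. For $\zeta:=\psi\circ T$ we have $aD\zeta=fD\psi(T)$. Thus \eqref{eq:influence} is a uniformly elliptic conormal problem for $\zeta$, and it has a unique smooth solution. Extend $\psi$ smoothly to $\R^d$, and set
\[
\Gamma(x,y):=f(x)\bigl(\Phi(x,y)-\Phi(x,T(x))-D_y\Phi(x,T(x))\cdot(y-T(x))\bigr).
\]
Taking $\phi=u_n-u$ in \eqref{eq:influence} removes the term linear in $b$. Therefore
\[
\mathcal R_n=\int_\Omega\Gamma(x,T_n(x))\,dx=\sum_{i=1}^n\int_{V_i}\Gamma(x,Y_i)\,dx.
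\]

\smallskip

\noindent\textbf{Step 1. The mean.}
We have $\Gamma(x,T_n(x))=\frac12f\,b\cdot D_y^2\Phi(x,T)b+O(|b|^3)$. By Theorem~\ref{thm:uniform} and \eqref{eq:scales}, every moment of $b(x)/\varepsilon_n$ is bounded uniformly in $x$ and $n$. Isotropy gives $\E\,\xi_d\otimes\xi_d=d^{-1}\E|\xi_d|^2\,I$. Theorem~\ref{thm:pointwise} and dominated convergence now yield $\varepsilon_n^{-2}\E\mathcal R_n\to\beta_\varphi$.

\smallskip

\noindent\textbf{Step 2. Dependence on the sample.}
Regard $\mathcal R_n$ as a function of $Y=(Y_1,\ldots,Y_n)\in(\Omega^*)^n$, with the $Y_i$ distinct. By \eqref{eq:variation}, the derivative of the masses $\mu(V_i)$ with respect to the weights $v_j$ is the Laplacian of a connected weighted graph. The implicit function theorem shows that the normalized weights are $C^1$ functions of $Y$, and hence so is $\mathcal R_n$.

Put $r:=\sup|b|$ and $\ell:=\min_{i\neq j}\ell_{ij}$. For $x\in V_i$ we have $|Y_i-T(x)|\leq r$ and $|x-X_i|\leq Cr$. Since $V_i$ is convex, and $u_n$ is convex and uniformly Lipschitz on $\R^d$,
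\begin{equation}
\label{eq:perimeter}
\sum_{j\neq i}|F_{ij}|\leq Cr^{d-1},\qquad\sum_{i<j}\ell_{ij}|F_{ij}|=\Delta u_n(\Omega)\leq C.
\end{equation}

Consider a variation $\dot Y$ with $|\dot Y|=1$. Write the induced variations of the affine functions as $\dot l_i(x)=(x-X_i)\cdot\dot Y_i+\alpha_i$, and set
\[
s_{ij}:=\dot l_i-\dot l_j=p_{ij}+\alpha_i-\alpha_j,\qquad p_{ij}(x):=(x-X_i)\cdot\dot Y_i-(x-X_j)\cdot\dot Y_j.
\]
The masses do not change, so \eqref{eq:variation} gives $\sum_j\ell_{ij}^{-1}\int_{F_{ij}}fs_{ij}=0$ for each $i$. Multiplying by $\alpha_i$ and summing, we get
\[
\sum_{i<j}\frac1{\ell_{ij}}\int_{F_{ij}}fs_{ij}^2=\sum_{i<j}\frac1{\ell_{ij}}\int_{F_{ij}}fs_{ij}p_{ij}.
\]
The Cauchy--Schwarz inequality and \eqref{eq:perimeter} imply
\begin{equation}
\label{eq:velocity}
\sum_{i<j}\frac1{\ell_{ij}}\int_{F_{ij}}s_{ij}^2\leq C\sum_{i<j}\frac1{\ell_{ij}}\int_{F_{ij}}p_{ij}^2\leq\frac{Cr^{d+1}}\ell.
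\end{equation}
Using \eqref{eq:variation} again,
\[
\dot{\mathcal R}_n=\sum_i\int_{V_i}D_y\Gamma(x,Y_i)\cdot\dot Y_i\,dx+\sum_{i<j}\int_{F_{ij}}\frac{\Gamma(x,Y_i)-\Gamma(x,Y_j)}{\ell_{ij}}\,s_{ij}\,d\mathcal H^{d-1}.
\]
We have $|V_i|\leq C/n$, and $|D_y\Gamma(x,y)|\leq Cr$ whenever $|y-T(x)|\leq r$. The first sum is thus bounded by $Cr/\sqrt n$, and the second by $Cr\sum_{i<j}\int_{F_{ij}}|s_{ij}|$. By \eqref{eq:perimeter}, \eqref{eq:velocity} and the Cauchy--Schwarz inequality,
\begin{equation}
\label{eq:gradient}
|D_Y\mathcal R_n|^2\leq C\Bigl(\frac{r^2}n+\frac{r^{d+3}}\ell\Bigr).
\end{equation}

\smallskip

\noindent\textbf{Step 3. The variance.}
Since $\PP(\ell\leq t)\leq Cn^2t^d$, we have $\E\ell^{-3/2}\leq Cn^{3/d}$. Theorem~\ref{thm:uniform}, \eqref{eq:gradient} and H\"older's inequality give
\[
\E|D_Y\mathcal R_n|^2\leq C\bigl(\delta_n^2\,n^{-1}+\delta_n^{d+3}\,n^{2/d}\bigr)\leq Cn^{-1-1/d}(\log n)^5.
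\]
The function $\mathcal R_n$ is bounded, and it is $C^1$ outside the sets $\{Y_i=Y_j\}$, which have codimension $d\geq2$. Hence it belongs to $H^1((\Omega^*)^n)$. The measure $\nu$ satisfies a Poincar\'e inequality, because $\Omega^*$ is smooth, bounded and connected and $g$ is bounded above and below. The product $\nu^{\otimes n}$ satisfies it with the same constant. Thus $\operatorname{Var}\mathcal R_n\leq C\,\E|D_Y\mathcal R_n|^2$, which is the asserted bound. The last assertion follows from the classical central limit theorem for $\sum_i\psi(Y_i)$.
\end{proof}

\end{document}
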